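# Uniform Isoperimetry in Percolation Clusters of Transitive Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that on every transitive graph and for every $p>p_c$, Bernoulli bond percolation contains an invariant random subgraph in which each finite cut extends to a cut of the ambient graph of comparable size. In particular, all finite sets in this subgraph satisfy the isoperimetric inequality of the ambient graph, up to one deterministic constant. The subgraph can be chosen to fill nearly all of the infinite clusters.

This extends to all transitive graphs a theorem of Benjamini, Lyons and Schramm on nonamenable Cayley graphs. It also answers questions of those authors and of Hutchcroft about $\mathbb Z^d$. The main tool is a representation of percolation as a configuration without large holes, damaged at places that are rare even conditionally on that configuration.

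## §1. Introduction

Which features of a graph survive when its edges are deleted at random? For potential theory, a basic feature is isoperimetry, since it controls flows, Sobolev inequalities and the decay of the heat kernel. In this paper we show that supercritical percolation on any transitive graph preserves it uniformly, once a small part of the configuration is discarded.

Let $G$ be an infinite, connected, locally finite graph. In **$p$-Bernoulli percolation** $\omega$, the edges are kept independently with probability $p$. The components of $\omega$ are its **clusters**, and $p_c(G)$ is the threshold for the appearance of infinite ones. Write $\partial_H S$ for the set of edges of a graph $H$ with exactly one endpoint in $S$. The **isoperimetric function** of $G$ is
$$\Phi_G(n):=\min\{|\partial_G S| : n\le |S|<\infty\}.$$

On a transitive graph with $p<1$, infinite clusters contain arbitrarily long unbranched paths, so their isoperimetric functions are bounded. Benjamini, Lyons and Schramm (1999), referred to below as BLS, found a way around this. They proved that on a nonamenable Cayley graph, every infinite cluster contains a nonamenable subgraph. Their theorems on speed and bounded harmonic functions rest on this fact. They asked whether supercritical percolation in $\mathbb Z^d$ likewise contains a subgraph of isoperimetric dimension $d$, or at least $d-\epsilon$ (BLS, Question 1.2). Hutchcroft (2023, Question 4.2) asked for a $d$-dimensional subgraph of positive density.

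Later work concentrated on *anchored* inequalities, which concern only connected sets containing a fixed vertex. These were obtained in various settings by Chen and Peres (2004), Pete (2008), Hermon and Hutchcroft (2021), and Martineau and Panagiotis (2025). Diskin, Lichev, Radhakrishnan, Sudakov and Verhoeven (2026) proved them on all transitive graphs. They built on the supercritical sharpness theorem of Diskin, Easo, Radhakrishnan, Sudakov and Tassion (2026), referred to below as DERST.

In the nonamenable case, an anchored inequality yields a subgraph with a uniform one (Virág 2000). In the amenable case it need not. Hutchcroft (2023) describes a unimodular random graph of anchored dimension $d$ in which no subgraph satisfies a nontrivial uniform inequality. The difficulty is that removing small bad sets can create large ones. Nor can one hope to find a quasi-isometric copy of $\mathbb Z^d$ in the cluster; see Grimmett and Holroyd (2012) and the discussion in Hutchcroft (2023). Nevertheless, the theorem of BLS holds in general.

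**Theorem 1.1.** *Let $G$ be a transitive graph and $p>p_c(G)$. Almost surely, every infinite cluster of $p$-Bernoulli percolation contains a nonempty subgraph $\omega'$ such that, for some $c>0$,*
$$|\partial_{\omega'}S|\ge c\,\Phi_G(|S|)\qquad\text{for all finite } S\subset V(\omega').$$

(See Theorem 5.1.) We actually compare the two graphs cut by cut. For $0<\epsilon\le1$, call a subgraph $H\subset G$ **$\epsilon$-faithful** in $G$ if for every finite $S\subset V(H)$ there is a finite $T\subset V(G)$ with
$$T\cap V(H)=S\qquad\text{and}\qquad \epsilon\,|\partial_G T|\le|\partial_H S|. \tag{1.1}$$
The first condition already gives $|\partial_HS|\le|\partial_GT|$, so the two cuts have comparable sizes.

**Theorem 1.2.** *Let $G$ be a transitive graph, $o\in V(G)$, $p>p_c(G)$ and $\eta>0$. Let $\omega$ be $p$-Bernoulli percolation. There are a constant $\epsilon>0$ and, on a larger probability space, a random subgraph $\omega'\subset\omega$ such that $\omega'$ is a.s. $\epsilon$-faithful in $G$, the law of $(\omega',\omega)$ is $\mathrm{Aut}(G)$-invariant, and*
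$$\mathbf P[o\in V(\omega')]\ge \mathbf P[\text{the cluster of $o$ is infinite}]-\eta .$$

(See Theorem 5.1.) Both questions above therefore have positive answers.

**Corollary 1.3.** *For $d\ge2$ and $p>p_c(\mathbb Z^d)$, the infinite cluster a.s. contains a subgraph $\omega'$ of positive density with $|\partial_{\omega'}S|\ge c|S|^{(d-1)/d}$ for all finite $S\subset V(\omega')$.*

For $p$ near 1, no symmetry is needed: isoperimetric dimension greater than 1 suffices (Corollary 3.4). Consequences for flows and random walks appear in Section 6.

For nonamenable $G$, Theorem 1.2 follows from the work cited above. For polynomial growth, we combine the pruning argument of Section 3 with a known renormalization. The main case is that of amenable graphs of superpolynomial growth, where that renormalization is not available.

Here is the idea in that case. Call $x$ a *hole* if the ball of a fixed large radius about $x$ meets no infinite cluster. If there were no holes, a few extra random edges would produce a faithful subgraph (Lemma 5.3). Holes are rare by DERST, but they depend on the configuration and might line up along its bottlenecks. We repair them by resampling, and show that the repaired places remain rare *given the repaired configuration* (Lemma 5.2). We must then delete these places again. Each removes many edges at once, at a probabilistic cost too small for the usual Peierls argument. Section 4 overcomes this by counting the positions of the deleted sets instead of the cutsets that pass through them.

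Several ingredients have ancestors.

- The pruning is a variant of that in Theorem 3.2 of BLS.
- Lemma 3.3 uses the random contraction of Karger (1993). Easo, Severo and Tassion (2024) used randomized algorithms to count cutsets in infinite graphs. That isoperimetric dimension greater than 1 implies $p_c<1$ was proved in 2026; see Hartarsky, Severo and Teixeira (2026) and the manuscripts cited there. Lemma 3.3 is an estimate of that kind, and we claim no novelty for it. We prove it because we need its dependence on the constants.
- Adding random edges to an everywhere percolating subgraph was studied by Benjamini and Tassion (2017).
- The resampling is inspired by Wilson (1996), Moser and Tardos (2010), and Gorodezky and Pak (2014).

## §2. Notation and Background

**Graphs, cuts and bonds.** Graphs are countable and locally finite, and may have multiple edges. An ambient graph is assumed to have only infinite components, and transitive graphs are assumed connected. When degrees are bounded, $\Delta\ge2$ denotes a bound. The ball $B(x,r)$ then has at most $\Delta^{r+1}$ vertices. If $\mathcal Q$ partitions $V(G)$ into finite **cells**, then $G/\mathcal Q$ is obtained by identifying each cell to a point, discarding loops and keeping multiple edges.

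A **cut** is a set $\partial S$ with $S$ finite. It determines $S$, and we say that it **surrounds** the vertices of $S$. We have $\partial(S\triangle T)=\partial S\triangle\partial T$. A **bond** is a minimal nonempty cut. We use two standard facts.

* (B1) Every cut $\partial S$ is a disjoint union of bonds $\partial S_1,\dots,\partial S_k$, and then $S=S_1\triangle\cdots\triangle S_k$.
* (B2) A nonempty cut $\partial S$ is a bond iff $S$ is connected and $G-S$ has no finite component.

For finite connected $S\neq\emptyset$, let $\overline S$ be the union of $S$ and the finite components of $G-S$. Then $\partial\overline S$ is a bond contained in $\partial S$.

For finite $Z$, put
$$\kappa(Z):=\min\{|\partial T|: Z\subset T,\ |T|<\infty\}.$$
By submodularity of $|\partial\,\cdot\,|$, there is a smallest minimizer, which we denote by $\widehat Z$.

**Faithful subgraphs.** Let $H$ be $\epsilon$-faithful in $G$. By (1.1), all its components are infinite and $|\partial_HS|\ge\epsilon\,\Phi_G(|S|)$. A subgraph that is $\epsilon'$-faithful in $H$ is $\epsilon\epsilon'$-faithful in $G$.

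If $\Phi_G(n)\to\infty$, the set of $\epsilon$-faithful subgraphs is closed in the product topology. Indeed, in (1.1) we may discard the components of $T$ that miss $S$, and $|T|$ is bounded in terms of $S$ and $\epsilon$. So for each $S$, only finitely many sets $T$ need be considered.

**Lemma 2.1 (Lifting from a Quotient).** *Let $G$ have degrees at most $\Delta$. Suppose that each cell $Q\in\mathcal Q$ lies in a connected set $Q^+$ of at most $N$ vertices, and that each vertex lies in $Q^+$ for at most $N$ cells $Q$. Let $H'$ be $\epsilon$-faithful in $G/\mathcal Q$. For $Q\in V(H')$, let $H_Q$ be a nonempty connected subgraph of $G$ with vertices in $Q^+$. Suppose that $H_Q$ and $H_{Q'}$ share a vertex whenever $Q$ and $Q'$ are adjacent in $H'$. Then $H:=\bigcup H_Q$ is $\epsilon/(3\Delta^2N^4)$-faithful in $G$.*

*Proof.* Let $S\subset V(H)$ be finite and $m:=|\partial_HS|$. Let $U$ be the set of $Q\in V(H')$ such that $H_Q$ meets $S$. Let $U_0\subset U$ consist of those with $V(H_Q)\not\subset S$. For $Q\in U_0$, the graph $H_Q$ contains an edge of $\partial_HS$, so $|U_0|\le Nm$.

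Every edge of $\partial_{H'}U$ has an endpoint in $U_0$, so $|\partial_{H'}U|\le\Delta N^2m$. Hence there is a finite union of cells $W$ with $|\partial W|\le\Delta N^2m/\epsilon$, whose cells belonging to $V(H')$ are exactly those of $U$. Let $U_1$ be the set of cells $Q$ such that $Q^+$ meets both $W$ and its complement. Then $|U_1|\le N|\partial W|$.

If $v\in V(H_Q)$ and $Q\notin U_0\cup U_1$, then
$$v\in S\iff Q\in U\iff Q\subset W\iff v\in W.$$
Thus $Y:=S\triangle(W\cap V(H))$ has at most $N(|U_0|+|U_1|)$ elements. The set $T:=W\triangle Y$ satisfies $T\cap V(H)=S$ and
$$|\partial T|\le|\partial W|+\Delta|Y|\le3\Delta^2N^4m/\epsilon.\qquad\blacksquare$$

**Growth, amenability and mass transport.** Let $G$ be transitive, and let $R(m)$ be the least radius of a ball with at least $m$ vertices. The inequality of Coulhon and Saloff-Coste (1993), in its form for transitive graphs (see Lyons and Peres 2016), is
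$$|\partial S|\ge \frac{|S|}{2R(2|S|)}. \tag{2.1}$$
So $|B(o,r)|\ge cr^d$ for all $r$ implies $|\partial S|\ge c'|S|^{(d-1)/d}$.

By the theorems of Gromov and Trofimov, either $|B(o,r)|\asymp r^d$ for an integer $d$, or $|B(o,r)|/r^d\to\infty$ for every $d$ (Woess 2000, Theorem 5.11). We speak of **polynomial** and **superpolynomial** growth. Linear growth forces $p_c=1$.

A graph is **amenable** if $\inf_S|\partial S|/|S|=0$. For amenable transitive $G$, the group $\mathrm{Aut}(G)$ is amenable and unimodular (Soardi and Woess 1990). Unimodularity gives the **Mass-Transport Principle**: $\sum_x m(x,o)=\sum_x m(o,x)$ for every diagonally invariant $m\ge0$ (Benjamini, Lyons, Peres and Schramm 1999). Also, Bernoulli percolation on such a graph has at most one infinite cluster (Burton and Keane 1989; see Lyons and Peres 2016).

**Supercritical percolation.** In the next three theorems, $G$ is transitive and $\omega$ is $p$-Bernoulli percolation with $p>p_c(G)$.

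**Theorem 2.2 (Supercritical Sharpness; DERST, Theorem 2).** *There is $c_0>0$ with the following property. If $S$ is finite and $Z$ is the union of the clusters meeting $S$, then for all $m\ge1$,*
$$\mathbf P[\,Z\text{ is finite and }\kappa(Z)\ge m\,]\le e^{-c_0m}.$$

**Theorem 2.3 (Local Uniqueness; Contreras, Martineau and Tassion 2024, Proposition 1.3).** *Suppose that $G$ has polynomial growth. With probability tending to 1 as $s\to\infty$, both of the following hold. A path in $\omega$ joins $B(x,10s)$ to the boundary of $B(x,100s)$. At most one cluster of the restriction of $\omega$ to $B(x,50s)$ meets both $B(x,20s)$ and the boundary of $B(x,50s)$.*

**Theorem 2.4 (Anchored Expansion; Hermon and Hutchcroft 2021).** *Suppose that $G$ is nonamenable. Almost surely, for each vertex $v$ of an infinite cluster, the ratios $|\partial_\omega S|/|S|$ over finite $\omega$-connected sets $S\ni v$ are bounded away from 0.*

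**Connected families.** Consider countably many objects $O$, each with a finite nonempty **support** $\operatorname{supp}O$ consisting of edges, and an **activity** $z(O)\ge0$. A finite family of objects is **connected** if the intersection graph of the supports is connected. Its activity is the product of the activities of its members. The following bound is standard; compare Kotecký and Preiss (1986).

**Lemma 2.5 (Summing over Connected Families).** *Suppose that for some $\alpha>0$ and every edge $e$,*
$$\sum_{O:\,e\in\operatorname{supp}O}z(O)\,e^{\alpha|\operatorname{supp}O|}\le\alpha. \tag{2.2}$$
*Then the connected families containing $O$ have total activity at most $z(O)e^{\alpha|\operatorname{supp}O|}$.*

*Proof.* Consider rooted trees labelled by objects, in which the children of a node carry distinct objects whose supports meet that of the node. Let $A_k(O)$ be the total activity of those with root $O$ and depth at most $k$. Then $A_0(O)=z(O)$ and
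$$A_{k+1}(O)\le z(O)\exp\Big(\sum_{e\in\operatorname{supp}O}\ \sum_{O':\,e\in\operatorname{supp}O'}A_k(O')\Big).$$
Induction gives $A_k(O)\le z(O)e^{\alpha|\operatorname{supp}O|}$. Every connected family has a spanning tree, so the lemma follows. $\blacksquare$

## §3. Geometry of Small Perturbations

In this section $G$ need not be transitive or have bounded degrees. We consider inequalities
$$|\partial S|\ge b\,|S|^a\qquad\text{for all finite }S\subset V(G), \tag{3.1}$$
where $0<a\le1$ and $b>0$. Put
$$\tau(a,b):=C_a\,\frac{\log(2+b)}{b},$$
where $C_a\ge3$ depends only on $a$ and is fixed in Lemma 3.3.

**Theorem 3.1 (Rare Deletions Leave a Faithful Subgraph).** *Suppose that $G$ satisfies (3.1). Let $0<\epsilon\le1/4$ and $\beta\ge8\tau(a,b)$. Let $D$ be a random set of edges such that*
$$\mathbf P\big[\,|F\setminus D|\le2\epsilon|F|\,\big]\le e^{-\beta|F|}\qquad\text{for every finite }F\subset E(G). \tag{3.2}$$
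*Then $G$ has an $\epsilon$-faithful subgraph $H$, using no edge of $D$, such that for every vertex $o$,*
$$\mathbf P[o\notin V(H)]\le e^{-\beta b/4}\le1/64.$$

The proof rests on two lemmas. A **foam** is a finite connected family of bonds in which no edge lies in more than two bonds. Here each bond is its own support. A foam surrounds a vertex if one of its bonds does.

**Lemma 3.2 (Pruning).** *Let $G$ be any graph with only infinite components, $D\subset E(G)$ and $0<\epsilon\le1/4$. There is an $\epsilon$-faithful subgraph $H$, using no edge of $D$, such that each vertex outside $H$ is surrounded by a foam whose union $F$ satisfies $|F\setminus D|\le2\epsilon|F|$.*

*Proof.* List the finite nonempty connected vertex sets of $G$ as $S_1,S_2,\dots$, each appearing infinitely often. Let $H_0:=(V(G),E(G)\setminus D)$. Call step $i$ *effective* if
$$S_i\subset V(H_{i-1})\qquad\text{and}\qquad|\partial\overline{S_i}\cap E(H_{i-1})|<\epsilon\,|\partial\overline{S_i}|.$$
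Both $\overline{S_i}$ and its boundary are taken in $G$. At an effective step, obtain $H_i$ by deleting all vertices of $\overline{S_i}$, and call the edges of $\partial\overline{S_i}\cap E(H_{i-1})$ *new* at step $i$. Otherwise, let $H_i:=H_{i-1}$. Put $H:=\bigcap_iH_i$. This depends measurably on $D$.

The graphs $H_i$ stabilize on each finite set. So every finite nonempty connected $S\subset V(H)$ satisfies
$$|\partial_HS|\ge|\partial\overline S\cap E(H)|\ge\epsilon\,|\partial\overline S|.$$
In particular, $H$ has no finite component. If $\partial_HS$ is a bond of $H$, then (B2) shows that $S$ is connected and $\overline S\cap V(H)=S$. Hence $T:=\overline S$ satisfies (1.1). For general $S$, decompose $\partial_HS$ by (B1) and take the symmetric difference of the resulting sets $T$. Thus $H$ is $\epsilon$-faithful.

The sets $S_i$ of effective steps are disjoint, and each edge of $\partial\overline{S_i}$ has an endpoint in $S_i$. So no edge lies in more than two of these bonds.

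We claim that if $i$ is effective, then each $e\in\partial\overline{S_i}\setminus D$ is new at some step $j\le i$. If $e$ is not new at step $i$, its endpoint outside $\overline{S_i}$ was first deleted at a step $j<i$. Its other endpoint survived that step. Hence $e\in\partial\overline{S_j}\cap E(H_{j-1})$, as claimed.

Now let $o$ be deleted at step $i$. In the intersection graph of the bonds of the effective steps up to $i$, take the component of $\partial\overline{S_i}$. It is a foam surrounding $o$; let $F$ be its union. By the claim, every edge of $F\setminus D$ is new for one of its bonds $\Pi$. Therefore $|F\setminus D|\le\epsilon\sum_\Pi|\Pi|\le2\epsilon|F|$. $\blacksquare$

**Lemma 3.3 (Counting Bonds).** *If $C_a$ is large enough, then for every $G$ satisfying (3.1) and every vertex $o$,*
$$\sum_{\text{bonds }\Pi\text{ surrounding }o}e^{-\tau(a,b)|\Pi|}\le1 .$$
*Consequently, the same sum over the bonds containing a given edge is at most 2.*

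*Proof.* Fix a finite $\Lambda\subset V(G)$. Start with the partition into the singletons of $\Lambda$ and the block $V(G)\setminus\Lambda$. As long as a finite block remains, take a smallest one, $C$, breaking ties by a fixed rule, and call it *active*. Choose an edge of $\partial C$ uniformly, and merge $C$ with the block at its other end.

Say that $C$ has level $k$ if $2^k\le|C|<2^{k+1}$. An active block at least doubles when it merges. Hence the active blocks of a given level are disjoint.

Let $\Pi=\partial S$ be a bond with $S\subset\Lambda$. Modify the procedure by choosing uniformly from $\partial C\setminus\Pi$, and stopping when $S$ is active. This is well defined, since $\partial C\subset\Pi$ forces $C=S$. The modified procedure never merges across $\Pi$, so it always stops with $S$ active. The probability of any of its runs under the original procedure is its modified probability multiplied by
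$$\prod_C\Big(1-\frac{|\partial C\cap\Pi|}{|\partial C|}\Big),$$
the product being over the blocks active before $S$.

For integers $0\le j<d$, concavity gives $\log(1-j/d)\ge-2j(\log d)/d$. At level $k$, we have $|\partial C|\ge b2^{ak}$ and $\sum_C|\partial C\cap\Pi|\le2|\Pi|$. Since $\log(2+x)/x$ is decreasing, it follows that
$$\mathbf P[S\text{ is ever active}]\ge\exp\Big(-4|\Pi|\sum_{k\ge0}\frac{\log(2+b2^{ak})}{b2^{ak}}\Big)\ge e^{-\tau|\Pi|/2}$$
for large $C_a$, where $\tau:=\tau(a,b)$.

At most one active block of each level contains $o$. Summing over bonds $\partial S$ with $o\in S\subset\Lambda$, we get
$$\sum_S e^{-\tau|\partial S|}\le\mathbf E\sum_{\text{active }C\ni o}e^{-\tau|\partial C|/2}\le\sum_{k\ge0}e^{-\tau b2^{ak}/2}\le1,$$
again for large $C_a$. Now let $\Lambda$ exhaust $V(G)$. Finally, a bond containing an edge surrounds one of its endpoints. $\blacksquare$

*Proof of Theorem 3.1.* Take $H$ from Lemma 3.2. Give each bond the activity $z(\Pi):=e^{-\beta|\Pi|/2}$. A foam with union $F$ has activity at least $e^{-\beta|F|}$. By (3.2), $\mathbf P[o\notin V(H)]$ is therefore at most the total activity of the foams surrounding $o$.

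Let $\alpha:=\beta/8$. Every bond has at least $b$ edges, so
$$z(\Pi)e^{\alpha|\Pi|}\le e^{-\beta b/4}e^{-\tau(a,b)|\Pi|}.$$
By Lemma 3.3, the sum in (2.2) is at most $2e^{-\beta b/4}\le2(2+b)^{-6}\le2/b\le\alpha$. Lemmas 2.5 and 3.3 now give the result. $\blacksquare$

The following extends Corollary 3.11 of BLS, which concerns nonamenable graphs.

**Corollary 3.4 (Graphs Without Symmetry).** *Given $a$, $b$ and $\eta>0$, there is $p_0<1$ such that for $p>p_0$, on every graph satisfying (3.1), $p$-Bernoulli percolation has a $(1/4)$-faithful subgraph containing each vertex with probability at least $1-\eta$.*

*Proof.* The probability that at least half the edges of $F$ are deleted is at most $(2\sqrt{1-p})^{|F|}$. Apply Theorem 3.1. $\blacksquare$

## §4. Deleting Edges in Groups

We shall need to delete whole sets of edges from a graph whose isoperimetric inequality has a small constant, $1/L$. A set of $m$ edges will have probability about $e^{-\gamma m}$, where $\gamma$ is fixed and $L$ is large. Theorem 3.1 does not apply to this situation. The next theorem does, provided that the total intensity of deletions is polynomially small in $L$.

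**Theorem 4.1 (Rare Groups Leave a Faithful Subgraph).** *Given $\Delta$ and $0<\gamma\le1$, there is $L_0$ such that for every integer $L\ge L_0$ there is $\epsilon>0$ with the following property. Let $\Sigma$ be a graph with degrees at most $\Delta$ and*
$$|\partial S|\ge|S|^{9/10}/L\qquad\text{for all finite }S\subset V(\Sigma). \tag{4.1}$$
*Let $(D_j)_{j\in J}$ be a countable family of finite edge sets, and let $\lambda_j\ge0$ satisfy*
$$\sum_{j:\,e\in D_j}\lambda_j\,e^{\gamma|D_j|}\le L^{-50}\qquad\text{for every edge }e. \tag{4.2}$$
*Let $\mathcal J\subset J$ be random, with $\mathbf P[J_0\subset\mathcal J]\le\prod_{j\in J_0}\lambda_j$ for all finite $J_0$. Then $\Sigma$ has an $\epsilon$-faithful subgraph $H$, using no edge of $D:=\bigcup_{j\in\mathcal J}D_j$, such that $\mathbf P[o\in V(H)]\ge3/4$ for every $o\in V(\Sigma)$.*

Throughout this section, $t:=L^{10}$, and $L$ is large in terms of $\Delta$ and $\gamma$. We first gather the vertices into large groups, along walks that seldom use any given edge.

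**Lemma 4.2 (Gathering).** *Under (4.1), there is a random family of walks $(W_x)_{x\in V(\Sigma)}$, where $W_x$ has at most $t$ edges and goes from $x$ to a vertex $\varphi(x)$, such that:*

(i) *every nonempty fiber of $\varphi$ has at least $t^2/4$ vertices;*

(ii) *for every edge, the number of walks using it is always at most $4t^3$, and has expectation at most $4t$.*

*Proof.* Consider the Markov chain that crosses each incident edge with probability $1/(2\Delta)$ and otherwise stays put. Its kernel $P$ is symmetric and lazy. The standard heat kernel bound under a 10-dimensional isoperimetric inequality (Morris and Peres 2005, Theorem 2) gives
$$P^t(x,y)\le C_\Delta(L^2/t)^5=C_\Delta t^{-4}.$$

Let $M:=t^2$. Assign the vertices independently and uniformly to classes $X_1,\dots,X_M$. Then $P^t(x,X_i)$ has mean $t^{-2}$ and is a sum of independent terms bounded by $C_\Delta t^{-4}$. By Chernoff's bound, for each $x$ the condition
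$$\frac1{2M}\le P^t(x,X_i)\le\frac2M\qquad\text{for all }i \tag{4.3}$$
fails with probability at most $2Me^{-c_\Delta t^2}$. It depends only on the classes of the vertices in $B(x,t)$, so it shares variables with at most $\Delta^{2t+1}$ other such conditions. The local lemma of Erdős and Lovász (1975) and compactness give a partition satisfying (4.3) for every $x$. Fix one.

Independently for all $x$ and $i$, let $W_x^i$ be a $t$-step trajectory of the chain from $x$, conditioned to end in $X_i$. By (4.3) and the symmetry of $P$, we have two estimates.

* For $y\in X_i$, the number of $x$ such that $W^i_x$ ends at $y$ has mean at least $M/2$.
* For an edge $e$, the number of pairs $(x,i)$ such that $W_x^i$ uses $e$ has mean at most $2M\sum_x\mathbf P_x[\text{the chain uses $e$ by time }t]\le2Mt$.

Both numbers are sums of independent indicators. The probability that the first is below $M/4$ is at most $e^{-t^2/16}$, and so is the probability that the second exceeds $4Mt$. Each of these bad events shares variables with at most $\Delta^{2t+5}$ others. By the local lemma and compactness, some choice of all the walks avoids every bad event. Fix it, choose $i$ uniformly from $\{1,\dots,M\}$, and let $W_x:=W_x^i$. $\blacksquare$

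Let $\Sigma_\varphi$ be the quotient of $\Sigma$ by the fibers of $\varphi$. We regard its edges as edges of $\Sigma$, so that its cuts are cuts of $\Sigma$. By (4.1) and (i), it satisfies (3.1) with
$$a=9/10,\qquad b=t^{17/10}/4. \tag{4.4}$$

The **route** of an edge $e=xy$ of $\Sigma$ is the walk from $\varphi(x)$ to $\varphi(y)$ made of $W_x$ reversed, $e$, and $W_y$. The **shadow** $A^*$ of an edge set $A$ is the set of edges whose routes use an edge of $A$. Thus $A\subset A^*$, and (ii) gives
$$|A^*|\le5\Delta t^3|A|,\qquad\mathbf E|A^*|\le5\Delta t|A|. \tag{4.5}$$

Let $\Pi=\partial S$ be a bond of $\Sigma$. The set $\partial(\varphi^{-1}S)$ consists of the edges whose routes cross $\Pi$ an odd number of times. It is a possibly empty cut of $\Sigma_\varphi$, contained in $\Pi^*$. Partition it into a family $\mathcal B(\Pi)$ of bonds of $\Sigma_\varphi$.

The next lemma is a parity argument in the spirit of Babson and Benjamini (1999) and Timár (2007).

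**Lemma 4.3 (Shadows and Coarse Bonds are Connected).** *The sets $\{f\}^*$ for $f\in\Pi$, together with the members of $\mathcal B(\Pi)$, form a connected family.*

*Proof.* Suppose not. Since the shadows cover each member of $\mathcal B(\Pi)$, we can split $\Pi$ into nonempty parts $\Pi_1$ and $\Pi_2$ with disjoint shadows, so that each member of $\mathcal B(\Pi)$ lies in $\Pi_1^*$ or in $\Pi_2^*$.

The union of the members lying in $\Pi_1^*$ is a cut, say $\partial U$. No route meets both parts. Hence $\partial U$ is exactly the set of edges whose routes cross $\Pi_1$ an odd number of times.

Let $Y$ be the finite set of $x$ such that $W_x$ crosses $\Pi_1$ an odd number of times. By the definition of a route, $\partial U=\Pi_1\triangle\partial Y$. So $\Pi_1=\partial(U\triangle Y)$ is a cut, contradicting the minimality of $\Pi$. $\blacksquare$

*Proof of Theorem 4.1.* Let $\epsilon:=\gamma/(80\log t)$, and take $H$ from Lemma 3.2. Choose the walks of Lemma 4.2 independently of $\mathcal J$. Given the walks, introduce three kinds of objects:

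| object | support | activity |
|---|---|---|
| index $j$ with $D_j\ne\emptyset$ | $D_j^*$ | $\lambda_j\exp(\gamma\lvert D_j\rvert/2)$ |
| edge $f$ of $\Sigma$ | $\{f\}^*$ | $t^{-5}$ |
| bond $B$ of $\Sigma_\varphi$ | $B$ | $\exp(-t^{-3/2}\lvert B\rvert)$ |

Fix $o$ and an edge $e_o$ at $o$. A *witness* is a connected family, consisting of a set of indices $J_0$, a set of edges $F_0$ and a set of bonds $\mathcal B$, with two properties. First, with $w:=\sum_{j\in J_0}|D_j|$,
$$|F_0|\le4\epsilon w,\qquad\sum_{B\in\mathcal B}|B|\le40\Delta tw. \tag{4.6}$$
Second, either some support contains $e_o$, or some $B\in\mathcal B$ surrounds the fiber containing $o$. The witness *occurs* if $J_0\subset\mathcal J$.

We claim that
$$\mathbf P[\text{some witness occurs}]\ge\tfrac12\,\mathbf P[o\notin V(H)]. \tag{4.7}$$
Condition on a value of $\mathcal J$ for which $o\notin V(H)$. Fix a foam $\Pi_1,\dots,\Pi_k$ as in Lemma 3.2, with union $F$, where $\Pi_1=\partial S$ and $o\in S$. Choose a finite $J_0\subset\mathcal J$ such that the sets $D_j$, $j\in J_0$, all meet $F$ and together cover $F\cap D$. Let $F_0:=F\setminus D$ and $\mathcal B:=\bigcup_i\mathcal B(\Pi_i)$. This family is connected, by Lemma 4.3 and the connectedness of the foam.

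Since $w\ge|F\cap D|\ge|F|/2$, the first inequality of (4.6) holds. By (4.5), $\sum_i|\Pi_i^*|$ has conditional mean at most $10\Delta t|F|\le20\Delta tw$. So the second inequality holds with conditional probability at least $1/2$.

If $W_o$ uses an edge $f\in\Pi_1$, then $e_o\in\{f\}^*$, which is contained in a support. Otherwise $\varphi(o)\in S$, and by (B1) some member of $\mathcal B(\Pi_1)$ surrounds the fiber containing $o$. This proves (4.7).

Now condition on the walks instead. By (4.6), the activity of a witness is at least
$$\exp\Big(\frac{\gamma w}2-20\epsilon w\log t-40\Delta t^{-1/2}w\Big)\prod_{j\in J_0}\lambda_j\ \ge\ \prod_{j\in J_0}\lambda_j .$$
Its activity therefore bounds the probability that it occurs.

We verify (2.2) with $\alpha:=\gamma/(10\Delta t^3)$. By (4.5), $\alpha|A^*|\le\gamma|A|/2$. A route has at most $2t+1$ edges, and $L^{-50}=t^{-5}$. So by (4.2), indices and edges together contribute at most $3(2t+1)t^{-5}$.

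For bonds, (4.4) gives $\tau(a,b)+\alpha\le t^{-3/2}/2$, whence
$$z(B)e^{\alpha|B|}\le e^{-t^{1/5}/8}\,e^{-\tau(a,b)|B|}.$$
By Lemma 3.3, bonds contribute at most $2e^{-t^{1/5}/8}$. The total is less than $\alpha$ for large $L$.

By Lemmas 2.5 and 3.3, the witnesses have total activity at most $\alpha+e^{-t^{1/5}/8}\le1/8$. Together with (4.7), this gives $\mathbf P[o\notin V(H)]\le1/4$. $\blacksquare$

## §5. The Whole Supercritical Phase

The following theorem contains Theorems 1.1 and 1.2.

**Theorem 5.1 (Faithful Subgraphs Exhaust the Infinite Clusters).** *Let $G$ be a transitive graph and let $\omega$ be $p$-Bernoulli percolation with $p>p_c(G)$. There are constants $\epsilon_k>0$ and, on a larger probability space, subgraphs $\omega_1\subset\omega_2\subset\cdots\subset\omega$ such that:*

(i) *the law of $(\omega,\omega_1,\omega_2,\dots)$ is $\mathrm{Aut}(G)$-invariant;*

(ii) *$\omega_k$ is a.s. $\epsilon_k$-faithful in $G$;*

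(iii) *a.s., every vertex of every infinite cluster belongs to some $\omega_k$.*

Fix a radius $r$. For a configuration $\eta$, let $Z_x(\eta)$ be the union of its clusters that meet $B(x,r)$. Call $x$ a **hole** of $\eta$ if $Z_x(\eta)$ is finite. Let $\mathbf P_q$ be the law of $q$-Bernoulli percolation, where $0<q<1$. For a nonempty finite list $l=(Z^1,\dots,Z^k)$ of finite vertex sets, put
$$\lambda_x(l):=\prod_{i=1}^k\mathbf P_q[Z_x=Z^i].$$

Let $\Lambda$ be a finite vertex set such that $G-\Lambda$ has no finite component. Let $\omega^\Lambda$ contain all edges of $G-\Lambda$, and each remaining edge independently with probability $q$.

**Lemma 5.2 (Repairs are Rare Given the Outcome).** *There is a coupling of $\omega^\Lambda$ with a configuration $\xi$ and with finite, possibly empty, lists $(\mathcal L_x)_{x\in\Lambda}$ of finite vertex sets, such that:*

(i) *$\xi$ has no holes;*

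(ii) *$\xi$ and $\omega^\Lambda$ agree on each edge that has no endpoint in any of the listed sets;*

(iii) *for all $A\subset\Lambda$ and all nonempty lists $(l_x)_{x\in A}$,*
$$\mathbf P[\mathcal L_x=l_x\text{ for all }x\in A\mid\xi]\le\prod_{x\in A}\lambda_x(l_x).$$

*Proof.* We consider only configurations containing all edges of $G-\Lambda$. There are finitely many, and their finite clusters and holes lie in $\Lambda$. Order $\Lambda$. Write $E_Z$ for the set of edges with an endpoint in $Z$.

Start from $\eta_0:=\omega^\Lambda$. If $\eta_{i-1}$ has a hole, let $x_i$ be the first one and $Z_i:=Z_{x_i}(\eta_{i-1})$. Let $\sigma_i$ be the restriction of $\eta_{i-1}$ to $E_{Z_i}$. Obtain $\eta_i$ by resampling all edges of $E_{Z_i}$ independently with parameter $q$.

No edge of an infinite cluster is ever resampled. So no hole is created, and $x_1\le x_2\le\cdots$. If all resampled edges come out open, then $Z_{x_i}$ strictly grows. Hence each hole disappears within $|\Lambda|$ steps with probability bounded below, and the procedure a.s. stops after some number $n$ of steps. Let $\xi:=\eta_n$, and let $\mathcal L_x$ list in order the sets $Z_i$ with $x_i=x$. Then (i) and (ii) hold.

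The event $\{Z_x=Z\}$ depends only on $E_Z$. Call $(x,Z,\sigma)$ a *pattern* if $Z\subset\Lambda$ and $\sigma$ is a configuration on $E_Z$ for which this event holds. Write $\mu$ for the product weight of a configuration on any set of random edges. For fixed $x$ and $Z\subset\Lambda$, the sum of $\mu(\sigma)$ over patterns is $\mathbf P_q[Z_x=Z]$.

Fix $\xi$ without holes, and any sequence of patterns $(x_i,Z_i,\sigma_i)_{i\le n}$. At most one run has this outcome and this sequence. Indeed, $\eta_n=\xi$, and $\eta_{i-1}$ must be $\eta_i$ overwritten by $\sigma_i$. Call the sequence *admissible* for $\xi$ if the configurations so defined do form a run. Since
$$\mu(\eta_{i-1})\,\mu(\eta_i|_{E_{Z_i}})=\mu(\eta_i)\,\mu(\sigma_i),$$
the probability of that run is
$$\mu(\eta_0)\prod_{i\le n}\mu(\eta_i|_{E_{Z_i}})=\mu(\xi)\prod_{i\le n}\mu(\sigma_i). \tag{5.1}$$

Next we determine which sequences are admissible. Overwriting by $\sigma_i$ automatically makes $x_i$ a hole with $Z_{x_i}=Z_i$. So the only condition is that no earlier vertex be a hole of $\eta_{i-1}$.

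Overwriting by $\sigma_i$ closes $\partial Z_i$ and changes no edge outside $E_{Z_i}$. By downward induction on $i$, the infinite clusters of $\eta_{i-1}$ are therefore the infinite components of $\xi-(Z_i\cup\cdots\cup Z_n)$. Hence the sequence is admissible iff, for every $i$ and every $y<x_i$,
$$B(y,r)\text{ meets an infinite component of }\xi-(Z_i\cup\cdots\cup Z_n).$$
It follows that *every subsequence of a sequence admissible for $\xi$ is admissible for $\xi$.*

Now prescribe, for each $x\in A$, the ordered list of patterns with first coordinate $x$. Deleting these patterns maps the admissible sequences having the prescribed lists into the admissible sequences. The map is injective, because the $x_i$ are in increasing order. By (5.1), the conditional probability of the prescribed lists given $\xi$ is at most the product of $\mu(\sigma)$ over the prescribed patterns. Summing over the configurations $\sigma$ gives (iii). $\blacksquare$

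When $G$ has superpolynomial growth, (2.1) gives $c_1>0$ with
$$|B(o,r)|\ge c_1r^{10}\quad\text{for all }r,\qquad|\partial S|\ge c_1|S|^{9/10}\quad\text{for all finite }S. \tag{5.2}$$

**Lemma 5.3 (Sprinkling When There are No Holes).** *Let $G$ be transitive and satisfy (5.2), and let $0<\delta<1$. There is $C$ such that the following holds for all large $r$. If $\xi$ is a fixed configuration without holes and $\zeta$ is $\delta$-Bernoulli percolation, then $\xi\cup\zeta$ contains an $e^{-Cr}$-faithful subgraph $\Sigma$ of $G$. Each vertex of an infinite cluster of $\xi$ belongs to $\Sigma$ with probability at least $3/4$.*

*Proof.* Put
$$\beta:=\delta^{2r+1}\Delta^{-2r-4}/8,\qquad n:=\lceil\beta^{-2}\rceil.$$
Let $K$ be the union of the infinite clusters of $\xi$. Choose a maximal family of disjoint $\xi$-connected subsets of $K$ of size $n$. Every $\xi$-component of the remainder has fewer than $n$ vertices and is $\xi$-adjacent to a chosen set; attach it to one. This partitions $K$ into $\xi$-connected *pieces*, of sizes between $n$ and $\Delta n^2$.

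For each vertex $v$, fix a nearest vertex $\psi(v)\in K$. It is within distance $r$ of $v$. The preimages of the pieces under $\psi$ form a partition $\mathcal Q$. The graph $G/\mathcal Q$ satisfies (3.1) with $a=9/10$ and $b=c_1n^{9/10}$. For large $r$, we have $\beta\ge8\tau(a,b)$.

For each edge $e=uv$ between distinct cells, fix a path of length at most $2r+1$ from $\psi(u)$ to $\psi(v)$ inside $B(u,r+1)$. Call $e$ *live* if this path lies in $\zeta$. Let $D$ be the set of edges of $G/\mathcal Q$ that are not live.

Any finite set $F$ of edges of $G/\mathcal Q$ contains at least $\Delta^{-2r-4}|F|$ edges whose paths are pairwise disjoint. They are live independently, and the mean number of live ones is at least $8\beta|F|$. By Chernoff's bound,
$$\mathbf P\big[\,|F\setminus D|\le4\beta|F|\,\big]\le e^{-\beta|F|}.$$
Theorem 3.1 gives a $2\beta$-faithful subgraph $H'$ of $G/\mathcal Q$ that uses only live edges and contains each cell with probability at least $3/4$.

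For a cell $Q$, let $Q^+$ be the $(2r+1)$-neighborhood of its piece. For $Q\in V(H')$, let $H_Q$ consist of the piece with its $\xi$-edges, together with the paths of the edges of $H'$ at $Q$. Lemma 2.1 applies with $N:=\Delta^{2r+3}n^2$. Since $N$ and $1/\beta$ are at most exponential in $r$, the graph $\Sigma:=\bigcup H_Q$ is as required. $\blacksquare$

**Proposition 5.4 (A Faithful Subgraph Near Every Vertex).** *Let $G$ be amenable and transitive, and let $p_c(G)<p<1$. There are $\epsilon>0$, $R<\infty$, and a coupling of $p$-Bernoulli percolation $\omega$ with a subgraph $H\subset\omega$ that is a.s. $\epsilon$-faithful in $G$, such that*
$$\mathbf P[B(x,R)\text{ meets }V(H)]\ge1/2\qquad\text{for all }x. \tag{5.3}$$

*Proof.* **Superpolynomial growth.** Choose $q\in(p_c,p)$, and define $\delta$ by $(1-q)(1-\delta)=1-p$. Take $c_0$ from Theorem 2.2 for the parameter $q$, and let $\gamma:=\min(c_0/4,1)$. We shall take $r$ large in terms of $G$, $p$ and $q$ only.

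For a nonempty list $l=(Z^1,\dots,Z^k)$, put
$$D(l):=\bigcup_i\partial\widehat{Z^i},\qquad\|l\|:=\sum_i\kappa(Z^i)\ge|D(l)|.$$
We claim that for large $r$ and every edge $e$,
$$\sum_{x}\ \sum_{l:\,e\in D(l)}\lambda_x(l)\,e^{\gamma\|l\|}\le e^{-r^2}. \tag{5.4}$$
If $Z_o$ is finite, then $\kappa(Z_o)\ge\kappa(B(o,r))\ge c_2r^9$ by (5.2). Theorem 2.2 therefore gives
$$u:=\mathbf E_q\big[e^{2\gamma\kappa(Z_o)};\ |Z_o|<\infty\big]\le\sum_{m\ge c_2r^9}e^{-c_0m/2}.$$
For each $l$, let $x$ send mass $\lambda_x(l)e^{\gamma\|l\|}$ to each endpoint of an edge of $D(l)$. This transport is diagonally invariant. By the Mass-Transport Principle, the left side of (5.4) is at most
$$\sum_l2\|l\|\,\lambda_o(l)\,e^{\gamma\|l\|}\le\frac2\gamma\sum_l\lambda_o(l)\,e^{2\gamma\|l\|}=\frac2\gamma\sum_{k\ge1}u^k .$$
This proves (5.4).

Fix $\Lambda$, and take $\omega^\Lambda$, $\xi$ and $(\mathcal L_x)$ from Lemma 5.2. Let $\zeta$ be an independent $\delta$-Bernoulli percolation. Let $\Sigma\subset\xi\cup\zeta$ be the subgraph of Lemma 5.3, which is a function of $(\xi,\zeta)$. By (5.2), it satisfies (4.1) with $L:=\lceil e^{Cr}/c_1\rceil$. For large $r$, we have $L\ge L_0$ and $e^{-r^2}\le L^{-50}$.

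Condition on $(\xi,\zeta)$, and apply Theorem 4.1 to $\Sigma$. The indices are the pairs $j=(x,l)$, and
$$D_j:=D(l)\cap E(\Sigma),\qquad\lambda_j:=\lambda_x(l),\qquad\mathcal J:=\{(x,\mathcal L_x):\mathcal L_x\text{ is nonempty}\}.$$
The hypotheses hold by (5.4) and Lemma 5.2(iii). We obtain a subgraph $H\subset\Sigma$ that is $\epsilon$-faithful in $G$, where $\epsilon$ does not depend on $\Lambda$.

Let $Z$ be any listed set. The graph $H$ uses no edge of $\partial\widehat Z$ and has only infinite components, so it has no vertex in $Z$. By Lemma 5.2(ii), $H\subset\omega^\Lambda\cup\zeta$.

Each ball $B(x,r)$ contains a vertex of an infinite cluster of $\xi$. Given $\xi$, that vertex lies in $H$ with probability at least $(3/4)^2$. So (5.3) holds with $R:=r$.

Finally, let $\Lambda$ exhaust $V(G)$, and take a subsequential weak limit of $(\omega^\Lambda\cup\zeta,H)$. The first coordinate of the limit is $p$-Bernoulli percolation. Inclusion, $\epsilon$-faithfulness and (5.3) all pass to the limit.

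**Polynomial growth.** Here $|B(o,r)|\asymp r^d$ with $d\ge2$. The constants $c$, $C_1$ and $b$ below do not depend on $s$.

Let $X$ be a maximal set of vertices with pairwise distances greater than $s$. Assign every vertex to a nearest point of $X$. This gives a partition $\mathcal Q$ into cells with $B(x,s/2)\subset Q_x\subset B(x,s)$. Every ball of radius $300s$ contains at most $C_1$ points of $X$. Obtain $G_s$ from $G/\mathcal Q$ by keeping one edge from each class of parallel edges. Its degrees are at most $C_1$.

We check that $G_s$ satisfies (3.1) uniformly in $s$. Let $U$ be a finite set of cells, with union $W$. Apply (2.1) to each of the first $s$ neighborhoods of $W$. This shows that at least
$$cs|W|^{(d-1)/d}\ge c's^d|U|^{1/2}$$
vertices outside $W$ lie within distance $s$ of $W$. Each of them is within distance $2s$ of the center of a cell incident to $\partial_{G_s}U$. Hence $|\partial_{G_s}U|\ge b|U|^{1/2}$.

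Call $x\in X$ *good* if the event of Theorem 2.3 holds at $x$. Let $\eta_s\to0$ be the probability that it fails. Let $D$ be the set of edges of $G_s$ with a bad endpoint. Suppose that at least half of a set $F$ of $m$ edges lies in $D$. Then among its at most $2m$ endpoints, there are at least $m/(2C_1^2)$ bad ones at mutual distances greater than $300s$. Such points are bad independently, so this has probability at most $4^m\eta_s^{m/(2C_1^2)}$.

For large $s$, Theorem 3.1 therefore gives a $(1/4)$-faithful subgraph $H'$ of $G_s$ that avoids $D$ and contains each cell with probability at least $1/2$. Fix such an $s$. Multiplicities in $G/\mathcal Q$ are bounded, so $H'$ is also faithful in $G/\mathcal Q$, with a smaller constant. It has no isolated vertices, so all its vertices are good.

For good $x$, choose a path $\pi_x$ as in Theorem 2.3. Let $Q_x^+:=B(x,101s)$, and let $H_{Q_x}$ be the cluster containing $\pi_x$ in the restriction of $\omega$ to $Q_x^+$. If $x$ and $y$ are adjacent in $H'$, their distance in $G$ is at most $2s+1$. So $\pi_y$ starts in $B(x,20s)$ and leaves $B(x,50s)$. By local uniqueness at $x$, its initial vertex belongs to $H_{Q_x}$. Lemma 2.1 now gives $H$, and (5.3) holds with $R:=11s$. $\blacksquare$

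*Proof of Theorem 5.1.* We may assume $p<1$.

Suppose first that $G$ is amenable. For the $\epsilon$ and $R$ of Proposition 5.4, the laws of pairs $(\omega,H)$ satisfying its conclusion form a nonempty compact convex set. The amenable group $\mathrm{Aut}(G)$ acts on this set continuously and affinely, so it fixes one such law.

Condition this law on the invariant event $\{H\ne\emptyset\}$. The function $\mathbf P[H\ne\emptyset\mid\omega]$ is invariant, hence a.s. constant by ergodicity. So $\omega$ remains $p$-Bernoulli percolation, and now $H$ is a.s. a nonempty subgraph of its unique infinite cluster.

Let $\omega_k$ be the union of the balls of radius $k$ in $\omega$ about the vertices of $H$. Then (i) and (iii) hold. Part (ii) is Lemma 2.1 with singleton cells and $N:=\Delta^{k+1}$.

For nonamenable $G$, we recall the argument of Virág (2000). The function $g(S):=|S|/k-|\partial_\omega S|$ is supermodular. Call a finite set $S$ a *core* if $g(S)>g(T)$ for every proper subset $T$. By supermodularity, a union of two cores is a core. Obtain $\omega_k$ from $\omega$ by deleting all vertices that lie in cores. These graphs increase with $k$, and (i) is clear.

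Let $S\subset V(\omega_k)$ be finite, and let $C$ be a core containing all its deleted neighbors. A smallest maximizer of $g$ among the subsets of $C\cup S$ is a core, so it lies in $C$. Hence
$$0\ge g(C\cup S)-g(C)\ge|S|/k-|\partial_{\omega_k}S|.$$
Taking $T:=S$ in (1.1) proves (ii) with $\epsilon_k:=1/(k\Delta)$.

Each $\omega$-component of a core has $g>0$. So Theorem 2.4 gives (iii). $\blacksquare$

**Remark 5.5 (The Hypotheses).** On nonamenable Cayley graphs, the theorem of BLS applies to every invariant percolation with a unique infinite cluster. Theorem 1.1 has no such extension. The uniform spanning tree of $\mathbb Z^2$ is invariant and connected, but has one end. Thus each of its infinite connected subgraphs contains arbitrarily large finite sets with one boundary edge.

The condition $p>p_c$ is also necessary when $p_c<1$. In that case, a nonempty faithful subgraph satisfies (3.1) with $a=1/2$. By Corollary 3.4, it still percolates after a small independent thinning.

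## §6. Flows and Random Walks

Let $\omega'$ and $\epsilon$ be as in Theorem 1.2. Since $\epsilon$ is deterministic, results that assume a uniform isoperimetric inequality apply to $\omega'$ with deterministic constants and no exceptional vertices. Write $\|\nabla f\|_{H}$ for the sum of $|f(x)-f(y)|$ over the edges $xy$ of $H$.

**Corollary 6.1 (Extension of Functions and Disjoint Paths).** *Almost surely, the following hold.*

(i) *Every finitely supported $f:V(\omega')\to\mathbb R$ has a finitely supported extension $\tilde f$ to $V(G)$ with $\epsilon\|\nabla\tilde f\|_G\le\|\nabla f\|_{\omega'}$.*

(ii) *For all disjoint $A,B\subset V(\omega')$ with $A$ finite, the maximal number of edge-disjoint paths from $A$ to $B\cup\{\infty\}$ in $\omega'$ is at least $\epsilon$ times that in $G$.*

*Proof.* Use the level sets of the positive and negative parts of $f$ to write $f=\sum_ic_i\mathbf 1_{S_i}$, with $\|\nabla f\|_{\omega'}=\sum_i|c_i|\,|\partial_{\omega'}S_i|$. Take $T_i$ from (1.1), and put $\tilde f:=\sum_ic_i\mathbf 1_{T_i}$. This proves (i).

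By Menger's theorem, the number in (ii) is the least size of a cut $\partial S$ with $A\subset S$ and $S\cap B=\emptyset$. The set $T$ in (1.1) inherits both constraints. $\blacksquare$

**Corollary 6.2 (Uniform Heat Kernel Bounds).** *Let $p_t$ be the transition kernel of lazy simple random walk on $\omega'$. There are deterministic $c,C>0$ such that a.s., for all $x,y\in V(\omega')$ and $t\ge1$:*

(i) *if $\inf_r|B(o,r)|/r^d>0$, then $p_t(x,y)\le Ct^{-d/2}$;*

(ii) *if $G$ has exponential growth, then $p_t(x,y)\le C\exp(-ct^{1/3})$.*

*Proof.* By (2.1) and faithfulness, $|\partial_{\omega'}S|/|S|$ is at least $c|S|^{-1/d}$ in case (i), and at least $c/\log(2|S|)$ in case (ii). Apply Theorem 2 of Morris and Peres (2005). $\blacksquare$

A transient transitive graph has at least cubic growth, so in that case the Green function of $\omega'$ is bounded by a deterministic constant. This is a uniform form of the transience of supercritical clusters, which was conjectured by BLS and proved by DERST.

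Corollary 6.1 concerns the $\ell^1$ norm of the gradient. Our pruning does not give the analogue for Dirichlet energy.

**Question 6.3.** Can $\omega'$ be chosen so that every finitely supported function on it extends to $G$ with its Dirichlet energy multiplied by at most a constant?

In the amenable case, invariance came from a fixed point theorem.

**Question 6.4.** Can $\omega'$ be chosen as an equivariant measurable function of $\omega$?
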